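# A Subspace Theorem for logarithms of algebraic numbers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the Schmidt–Schlickewei Subspace Theorem, with the same exponent, to linear forms $a+b_1\log\alpha_1+\dots+b_N\log\alpha_N$. The $\alpha_k$ are algebraic, and the logarithms may be complex or $p$-adic. For rational $\alpha_k$ we deduce the optimal lower bound in terms of the product of the coefficients, and the optimal $p$-adic lower bound. We also show that the digit expansions of $\pi$ and $\log2$ have superlinear complexity in every base, so that no finite automaton generates them. The constants are ineffective.

## 1. Introduction

### 1.1 Previous results

Hu and Le [HL] proved that $a^x+b^y=c^z$ has at most three solutions when the bases are coprime and the largest exceeds $5\times10^{27}$. Miyazaki and Pink [MP] then obtained the sharp bound two, except when $\{a,b\}=\{3,5\}$ and $c=2$. Like much of the theory of exponential Diophantine equations, these results rest on lower bounds for complex and $p$-adic linear forms
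$$\Lambda=b_0+b_1\log\alpha_1+\dots+b_N\log\alpha_N,\qquad B=\max_k|b_k|.$$
The basic question behind that theory is how small such forms can really be.

For fixed $\alpha_k$, Baker's method gives effective lower bounds $B^{-C}$. The exponent $C$ grows with the heights of the $\alpha_k$ [Ma], and in the $p$-adic case also with $p$ [Yu]. Lang and Waldschmidt conjectured much stronger bounds, governed by the product of the coefficients [La].

The strongest ineffective results known to me are recent.

* OpenAI [OA] proved that $\pi$ has irrationality exponent $2$. Liu, Jiang and Zhang [LJZ] and G. V. Chudnovsky [C1] proved the same for logarithms of positive rationals other than $1$.
* G. V. Chudnovsky [C2] proved $|\Lambda|\gg B^{-N-\varepsilon}$ for real logarithms of multiplicatively independent positive rationals. For algebraic $\alpha_k$, see [C3, CC].
* Results of Ridout type for $\pi$ appear in [Y, Z].

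These are analogues of particular consequences of the Subspace Theorem [S1, S2]. We prove an analogue of the theorem itself, with any number of variables, forms and places.

### 1.2 The main theorem

Let $F$ be a number field. For a place $v$, let $|\cdot|_v$ extend the usual real or $p$-adic absolute value of $\mathbb Q$. Put $n_v=[F_v:\mathbb Q_v]/[F:\mathbb Q]$, and let $\mathbb C_v$ be the completion of an algebraic closure of $F_v$. Write
$$\|\mathbf x\|_v=\max_k|x_k|_v,\qquad H(\mathbf x)=\prod_v\|\mathbf x\|_v^{n_v}.$$

Fix $N\ge1$, $R\ge0$ and points $\boldsymbol\alpha_1,\dots,\boldsymbol\alpha_R\in(F^\times)^N$. No independence is assumed. For $j\in\mathbb Z^R$ put $\boldsymbol\alpha^j=\boldsymbol\alpha_1^{j_1}\cdots\boldsymbol\alpha_R^{j_R}$. Products, exponentials and logarithms of vectors are taken coordinatewise. Let $n=N+R$, and write points of $F^n$ as $\mathbf x=(\mathbf a,\mathbf b)\in F^R\times F^N$.

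We use two kinds of linear form at a place $v$.

* An *algebraic form* is $e\cdot\mathbf b$, with $e\in F^N$.
* A *logarithmic form* is $j\cdot\mathbf a+\ell\cdot\mathbf b$, with $j\in\mathbb Z^R$, $\ell\in\mathbb C_v^N$ and $\exp\ell=\boldsymbol\alpha^j$. For finite $v$, the vector $\ell$ must lie in the domain of convergence of $\exp$.

A hyperplane is *special* if it has an equation $e\cdot\mathbf b=0$ with $0\ne e\in\mathbb Z^N$, or an equation $j\cdot\mathbf a=0$ with $0\ne j\in\mathbb Z^R$ and $\boldsymbol\alpha^j=1$.

**Theorem 1.** *Let $S$ be a finite set of places of $F$. For each $v\in S$, let $\mathcal L_v$ consist of some algebraic forms with linearly independent vectors $e$, together with some logarithmic forms with linearly independent vectors $j$. Let $\varepsilon>0$. Then*
$$\Pi(\mathbf x):=\prod_{v\in S}\ \prod_{L\in\mathcal L_v}\left(\frac{|L(\mathbf x)|_v}{\|\mathbf x\|_v}\right)^{n_v}\gg H(\mathbf x)^{-n-\varepsilon}$$
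*for all $\mathbf x\in F^n$ outside a finite union of hyperplanes. If all the vectors $e$ are rational, these hyperplanes can be taken special.*

Here and in the corollaries, the implied constants depend on $\varepsilon$ and on the fixed data. The case $R=0$ is the classical Subspace Theorem, which our proof does not use.

### 1.3 Consequences

Write $b^+=\max(1,|b|)$, and let $\langle y\rangle$ be the distance from $y$ to the nearest integer.

**Corollary 2.** *Let $\alpha_1,\dots,\alpha_N$ be multiplicatively independent positive rationals. Let $S_0$ be a finite set of primes at which they are all units. Put*
$$\Lambda_\infty=b_0+\sum_k b_k\log\alpha_k,\qquad \Lambda_p=b_0+\sum_k b_k\log_p\alpha_k,$$
*where $\log_p$ is the $p$-adic logarithm. For all integers $b_0,\dots,b_N$ with $(b_1,\dots,b_N)\neq0$,*
$$|\Lambda_\infty|\prod_{p\in S_0}|\Lambda_p|_p\gg\frac{B^{-\varepsilon}}{b_1^+\cdots b_N^+}.\tag{1}$$
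*In particular, $|\Lambda_p|_p\gg B^{-N-1-\varepsilon}$. Moreover, for all integers $q\ge1$,*
$$\langle q\log\alpha_1\rangle\cdots\langle q\log\alpha_N\rangle\gg q^{-1-\varepsilon}.\tag{2}$$

By the box principle, all three bounds are optimal up to $\varepsilon$. Even for $S_0=\emptyset$, (1) strengthens [C2] by replacing $B^N$ with the product of the coefficients.

**Corollary 3.** *Fix pairwise coprime integers $a,b,c>1$. If $x,y,z$ are positive integers and $c^z$ divides $a^x\pm b^y$, then*
$$c^z\ll xy\max(x,y)^{1+\varepsilon}.$$

For odd $a,b$ this gives $\operatorname{ord}_2(a^x\pm b^y)\le(3+\varepsilon)\log\max(x,y)/\log2+O(1)$. The effective $2$-adic estimate used in [HL] has size $\log a\,\log b\,(\log\max(x,y))^2$.

**Corollary 4.** *Let $F$ be $\mathbb Q$ or an imaginary quadratic field. Let $\xi=\beta\log\alpha$ be a nonzero real number, with $\alpha,\beta\in F^\times$ and any determination of the logarithm. Examples are $\pi$, $\log 2$ and $\arctan\frac12$.*

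*(a) Fix integers $c_1,\dots,c_N$ and a finite set $S_0$ of primes. If $b_1,\dots,b_N$ are nonzero integers composed of primes in $S_0$, and $q=\sum c_kb_k\ne0$, then $\langle q\xi\rangle\gg(\max_k|b_k|)^{-\varepsilon}$.*

*(b) Let $P(l)$ be the number of distinct blocks of length $l$ in the expansion of $\xi$ in an integer base $g\ge2$. Then $P(l)/l\to\infty$. In particular, the expansion is not generated by a finite automaton.*

Adamczewski and Bugeaud [AB] proved (b) for algebraic irrationals, and our deduction of it follows theirs. Arguments based on the irrationality exponent or on Ridout's theorem have given linear lower bounds for $P(l)$ [FM, BK]. To my knowledge, (b) was open for both $\pi$ and $\log2$.

### 1.4 Method and limits

The proof builds on [OA]. From that paper come the separated weights, the passage from a curve inequality to interpolation, the truncation of logarithms, and the dichotomy in the expansion of an interpolation determinant. These draw in turn on ideas of Roth, Philippon and Laurent. Section 3 adapts the interpolation argument of [OA] to our setting.

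The new step is to treat the determinant as a polynomial in $m$ hypothetical solutions. We show that, up to a negligible error, this one polynomial vanishes along each form in Theorem 1 to an order that is almost $1/n$ of its degree (Lemma 7). The savings from different forms and places then add up.

The results are ineffective and concern fixed $\alpha_k$. They therefore do not improve the count of solutions in [MP]. When $b_0=0$, inequality (1) is still one factor $B$ weaker than the Lang–Waldschmidt prediction.

## 2. Reductions and parameters

### 2.1 Reduction to rational vectors $e$

Suppose that Theorem 1 is known when all the $e$ are rational. Let $\omega_1,\dots,\omega_f$ be a $\mathbb Q$-basis of $F$, and put $\mathbf x'=(\omega_1\mathbf x,\dots,\omega_f\mathbf x)$. In $(F^\times)^{Nf}$, take the $Rf$ points that have one of $\boldsymbol\alpha_1,\dots,\boldsymbol\alpha_R$ in one block and $1$ in the other blocks.

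If $L$ is logarithmic, then each $\omega_lL(\mathbf x)$ is a logarithmic form in the $l$-th block of $\mathbf x'$. If $L=e\cdot\mathbf b$, expand the coordinates of $\omega_le$ in the basis. This writes $\omega_lL(\mathbf x)$ as an algebraic form in $\mathbf x'$ with rational coefficients. These forms are independent, because vectors $e$ independent over $F$ give vectors $\omega_le$ independent over $\mathbb Q$.

The new product is $\asymp\Pi(\mathbf x)^f$, the new dimension is $nf$, and $H(\mathbf x')\asymp H(\mathbf x)$. A special hyperplane for $\mathbf x'$ pulls back to a proper hyperplane for $\mathbf x$, since the $\omega_l$ are independent over $\mathbb Q$. The general case follows.

Multiplying a form by a nonzero constant changes only the implied constant. So from now on all $e$ lie in $\mathbb Z^N$. At a place $v\mid p$ we replace $(j,\ell)$ by $p^3(j,\ell)$, so that $\|\ell\|_v\le p^{-3}$.

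### 2.2 A sequence of counterexamples

Assume that the theorem fails, and enumerate the special hyperplanes. For each $l\ge1$ there is a point $\mathbf x$ outside the first $l$ of them (or all of them, if there are fewer) such that
$$\Pi(\mathbf x)<\big(e^{l+1}H(\mathbf x)\big)^{-n-\varepsilon}.$$
Put $w=\lfloor\log H(\mathbf x)\rfloor+l+1$. Then $\Pi(\mathbf x)<e^{-(n+\varepsilon)w}$.

Pass to a subsequence along which each quantity $-w^{-1}\log(|L(\mathbf x)|_v/\|\mathbf x\|_v)$ has a limit in $[0,\infty]$. Discard the forms whose limit is $0$. For the others, choose positive real numbers $c_{v,L}$ strictly below the limits, with
$$\kappa:=\sum_{v\in S}n_v\sum_{L\in\mathcal L_v}c_{v,L}>n .$$
We obtain a sequence of pairs $(\mathbf x,w)$ with $w\to\infty$ and
$$\log H(\mathbf x)\le w,\qquad |L(\mathbf x)|_v\le e^{-c_{v,L}w}\|\mathbf x\|_v\quad(v\in S,\ L\in\mathcal L_v).\tag{3}$$
Each special hyperplane contains only finitely many terms of the sequence.

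### 2.3 Parameters

As $Q\downarrow1$, we have $(Q^{1-n}-Q^{-n})/(1-Q^{-n})\to1/n>1/\kappa$. Fix $Q>1$ close to $1$. Choose a rational $\theta$ slightly below $Q^{-n}$, and then $A$ slightly below $Q\theta$. Finally choose small rationals $\delta,\sigma\in(0,1)$. We can arrange that
$$\theta<A<Q\theta,\qquad(1+2\sigma)Q^n\theta<1,\qquad \kappa\rho>1-\theta,\tag{4}$$
where $\rho=(1-\delta)(A-\theta)$.

For a large integer $m$, put
$$K=\lfloor Q^m\rfloor,\qquad d=N+m,\qquad \eta=\sigma/d,\qquad J=\{0,\dots,K-1\}^R.$$
If $R=0$, then $J$ has one element. For a multi-index $s$, we write $|s|$ for the sum of its entries.

## 3. Interpolation

Embed $F$ in $\mathbb C$. Let $(\mathbf a_i,\mathbf b_i)\in\mathbb C^n$ for $1\le i\le m$, and let $w=(w_1,\dots,w_m)$ be a vector of positive integers. Consider three conditions.

* **(I1)** $w_i>d!\,(\eta\theta)^{-d}m^Nw_1\cdots w_{i-1}$ for all $i$. In particular, $w_i\ge m^2$.
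* **(I2)** Each $\mathbf b_i$ is nonzero, and no nonzero $e\in\mathbb Z^N$ satisfies $e\cdot\mathbf b_i=0$ for $N$ different indices $i$.
* **(I3)** For each $i$, the pairs $(\boldsymbol\alpha^j,j\cdot\mathbf a_i)$ with $j\in J$ are distinct.

Grade $\mathbb C[Y_1,\dots,Y_N,X_1,\dots,X_m]$ by $\deg Y_k=mK$ and $\deg X_i=w_i$. For $j\in J$, the formulas
$$Y=\boldsymbol\alpha^j(1+t),\qquad X_i=u_i-j\cdot\mathbf a_i+\mathbf b_i\cdot\log(1+t)\tag{5}$$
define local coordinates $t_1,\dots,t_N,u_1,\dots,u_m$ centred at a point $p_j$ of $G=(\mathbb C^\times)^N\times\mathbb C^m$. The *weight* of $t^su^\beta$ is $m|s|+w\cdot\beta/\theta$. The *order* of a power series is the least weight of its monomials.

**Proposition 5.** *Let $m$ be large in terms of $N,R,Q,\theta,\sigma$, and assume (I1)–(I3). Then there are arbitrarily large $D$ such that the Taylor coefficients of weight $<D$, at all the points $p_j$, can be prescribed arbitrarily for a polynomial of degree $\le D$.*

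### 3.1 A curve inequality

Let $C\subset\mathbb C^d$ be an irreducible curve. Summing over points $P$ of its smooth projective model, define
$$\deg C=\sum_P\max\Big(0,\ \max_y\frac{-\operatorname{ord}_Py}{\deg y}\Big),$$
$$\operatorname{mult}C=\sum_{j\in J}\ \sum_{P\mapsto p_j}\min_{k,i}\Big(\frac{\operatorname{ord}_Pt_k}{m},\ \frac{\theta\operatorname{ord}_Pu_i}{w_i}\Big).$$
Here $y$ runs over the coordinates $Y_k,X_i$. We claim that
$$\deg C\ge(1+\sigma)\operatorname{mult}C.\tag{6}$$
Suppose that $C$ violates (6). Then $C$ passes through some $p_j$.

**Step 1: an auxiliary polynomial.** By (4), $(1+2\sigma)^dK^n\theta^m<1$ for large $m$. This number is the limiting ratio, as $D\to\infty$, of conditions to unknowns when we ask for a polynomial of degree $\le D$ and order $\ge(1+2\sigma)D$ at every $p_j$. So a nonzero such polynomial $\Psi$ exists for large $D$.

Consider the commuting derivations
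$$Y_k\frac{\partial}{\partial Y_k}+\sum_ib_{ik}\frac\partial{\partial X_i}\quad(1\le k\le N),\qquad \frac\partial{\partial X_i}\quad(1\le i\le m).$$
They form a frame on $G$ and do not increase degrees. In the coordinates (5), they are $(1+t_k)\partial/\partial t_k$ and $\partial/\partial u_i$. Give them the weights $m$ and $w_i/\theta$, respectively.

A derivative of $\Psi$ of weight $\le\sigma D$ has order $\ge(1+\sigma)D$ at each $p_j$. If it were nonzero on $C$, it would have at least $(1+\sigma)D\operatorname{mult}C$ zeros and at most $D\deg C$ poles there. Hence it vanishes on $C$.

For $0\le k\le d$, consider the common zero set in $G$ of the derivatives of $\Psi$ of weight $\le k\eta D$. Choose irreducible components $Z_k$ of these sets with
$$C\cap G\subset Z_d\subset\dots\subset Z_0.$$
Their dimensions lie between $1$ and $d-1$, so $Z_k=Z_{k+1}=:Z$ for some $k$.

Let $r\geq 1$ be the codimension of $Z$, and let $(\mathcal O,\mathfrak m)$ be the local ring of $G$ along $Z$. Let $\mathfrak a\subset\mathcal O$ be generated by the derivatives of weight $\le k\eta D$. Then $\mathcal O/\mathfrak a$ has finite length. By Leibniz's rule, every derivative of weight $\le\eta D$ of an element of $\mathfrak a$ lies in $\mathfrak m$.

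**Step 2: two estimates for the length.** Each derivation defines an element of the normal space $\mathcal N=(\mathfrak m/\mathfrak m^2)^*$, which has dimension $r$ over $\mathbb C(Z)$. A *frame basis* is a set of $r$ of our frame derivations that gives a basis of $\mathcal N$. A *coordinate basis* is a set of $r$ coordinates $y$ such that the $\partial/\partial y$ give a basis of $\mathcal N$.

Let $\mathcal B=\{\partial_1,\dots,\partial_r\}$ be a frame basis. Choose $f_1,\dots,f_r\in\mathfrak m$ such that $(\partial_if_l)$ is the identity matrix modulo $\mathfrak m$. Suppose that
$$\sum_{|\gamma|=s}c_\gamma f^\gamma\in\mathfrak a+\mathfrak m^{s+1},\qquad c_\gamma\in\mathcal O.$$
If $|\gamma|=s$ and $\partial^\gamma$ has weight $\le\eta D$, applying $\partial^\gamma$ gives $\gamma!\,c_\gamma\in\mathfrak m$. Thus the monomials $f^\gamma$ with $\operatorname{wt}\partial^\gamma\le\eta D$ are independent in the associated graded ring of $\mathcal O/\mathfrak a$. Their number is at least the volume of the corresponding simplex, so
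$$\operatorname{length}\mathcal O/\mathfrak a\ge\frac{(\eta D)^r}{r!\prod_{\partial\in\mathcal B}\operatorname{wt}\partial}.$$

Now let $I$ be a coordinate basis. The coordinates outside $I$ form a transcendence basis of $\mathbb C(Z)$. Over the field they generate, $Z$ is an isolated zero of the generators of $\mathfrak a$, viewed as polynomials in the $r$ variables of $I$.

Substitute $y\mapsto y^{\deg y}$ for $y\in I$. This is a finite free extension, so it multiplies the total multiplicity of that zero by $\prod_{y\in I}\deg y$. The new polynomials have ordinary degree $\le D$. Bézout's inequality for isolated zeros, applied to $r$ general linear combinations of them, gives
$$\operatorname{length}\mathcal O/\mathfrak a\le D^r\Big/\prod_{y\in I}\deg y.$$
Therefore, for every coordinate basis $I$ and every frame basis $\mathcal B$,
$$\prod_{y\in I}\deg y\le r!\,\eta^{-r}\prod_{\partial\in\mathcal B}\operatorname{wt}\partial.\tag{7}$$

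**Step 3: differential equations on $Z$.** Let $\Theta$ be the set of $i$ for which $\partial/\partial X_i$ is nonzero in $\mathcal N$. We show that every frame basis contains all the $\partial/\partial X_i$ with $i\in\Theta$.

Otherwise, let $i\in\Theta$ be the largest index omitted by some frame basis $\mathcal B$. Some other frame basis contains $\partial/\partial X_i$. By maximality of $i$, that basis contains all $\partial/\partial X_l$ with $l\in\Theta$ and $l\ge i$. These are therefore independent, and the corresponding $X_l$ extend to a coordinate basis $I$. Each index $l>i$ occurs in both $I$ and $\mathcal B$, or in neither. Cancelling these $w_l$ in (7) gives
$$w_i\le d!\,(\eta\theta)^{-d}m^Nw_1\cdots w_{i-1},$$
contrary to (I1).

It follows that no linear relation among the frame derivations in $\mathcal N$ involves $\partial/\partial X_i$ with $i\in\Theta$. These relations are the tangent vectors to $Z$. So the member of the dual frame corresponding to $\partial/\partial X_i$ vanishes on $Z$:
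$$dX_i=\sum_kb_{ik}\,\frac{dY_k}{Y_k}\quad\text{on }Z\qquad(i\in\Theta).\tag{8}$$

Let $P$ be a prime divisor on a normal projective model of $Z$, with local equation $f$. Put $e_P=(\operatorname{ord}_PY_k)_k\in\mathbb Z^N$. Choose a derivation $\partial$ of the local ring at $P$ with $\partial f=1$. By (8), $\partial X_i-(e_P\cdot\mathbf b_i)/f$ is regular at $P$. A pole of $X_i$ would give $\partial X_i$ a pole of order at least two. Hence $X_i$ has no poles, and
$$X_i\text{ is constant on }Z,\qquad e_P\cdot\mathbf b_i=0\qquad(i\in\Theta).\tag{9}$$

**Step 4: the contradiction.** Suppose that $r=|\Theta|$. Then $\Theta\neq\emptyset$, and the $X_i$ with $i\in\Theta$ form a coordinate basis. So the $Y_k$ are algebraically independent on $Z$. This contradicts (8) and (9), because $\mathbf b_i\ne0$.

Thus $r>|\Theta|$. Apply (7) to a coordinate basis containing all $X_i$ with $i\in\Theta$. All the $w_i$ cancel, and we get
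$$K\le K^{r-|\Theta|}\le r!\,(d/\sigma\theta)^r.$$
Since $K$ grows exponentially with $m$, this forces $r\ge2N$ for large $m$. As $r\le N+|\Theta|$, we have $|\Theta|\ge N$. By (9) and (I2), every $e_P$ is zero. So $Y$ is constant on $Z$, and so is at least one $X_i$.

By (I3), the curve $C$ contains only one of the points $p_j$, and $t=0$ on $C$. Choose $X_l$ nonconstant on $C$. The function $u_l=X_l+j\cdot\mathbf a_l$ has at most $w_l\deg C$ zeros on $C$. Hence $\operatorname{mult}C\le\theta\deg C$. Since $(1+\sigma)\theta<1$, the curve satisfies (6) after all. This proves (6).

### 3.2 Proof of Proposition 5

Choose a positive integer $D_0$ that is an integer multiple of $mK$ and of all $w_i$ and $w_i/\theta$. Embed $\mathbb C^d$ in projective space by all monomials of degree $\le D_0$, and let $\mathcal X$ be the closure.

Let $\mathcal I$ be the ideal sheaf that is trivial away from the $p_j$ and is generated, in the completed local ring at $p_j$, by the $t_k^{D_0/m}$ and the $u_i^{\theta D_0/w_i}$. These local ideals have finite colength, so they define an algebraic ideal sheaf. Let $\mathcal X'$ be the blow-up of $\mathcal I$, let $E$ be its exceptional divisor, and let $\mathcal H$ be the pullback of the hyperplane class.

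The strict transform of a curve $C\subset\mathbb C^d$ has intersection number $D_0\deg C$ with $\mathcal H$, and $D_0\operatorname{mult}C$ with $E$. A curve lying over the boundary of $\mathcal X$ misses $E$. On a contracted curve, $-E$ is positive. So (6) shows that $\mathcal H-(1+\sigma)E$ is nef.

For small rational $\sigma'>0$, the class $\mathcal H-\sigma'E$ is ample. The class $\mathcal H-E$ is a strict convex combination of these two classes, so it is ample [Lz, Corollary 1.4.10]. For large $k$, [Lz, Lemma 5.4.24] and Serre vanishing give
$$H^1(\mathcal X,\mathcal I^k(k))=H^1\big(\mathcal X',\mathcal O(k(\mathcal H-E))\big)=0.$$
Hence the sections of $\mathcal O_{\mathcal X}(k)$ realise all classes modulo $\mathcal I^k$. For large $k$, these sections are restrictions of forms of degree $k$, so they are polynomials of degree $\le kD_0$. Every element of $\mathcal I^k$ has order $\ge kD_0$ at each $p_j$. The proposition follows with $D=kD_0$. ∎

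## 4. The determinant

Fix a large $m$. From the sequence in §2.2, choose successively pairs $(\boldsymbol\xi_1,w_1),\dots,(\boldsymbol\xi_m,w_m)$ satisfying (I1)–(I3). This is possible because each step asks only that $w_i$ be large and that $\boldsymbol\xi_i$ avoid finitely many special hyperplanes.

For (I3) this is clear. For (I2), consider each subset of the earlier indices, including the empty set. If the rational vectors orthogonal to the corresponding $\mathbf b_l$ form a nonzero space, choose a nonzero integer vector $e$ in it and require $e\cdot\mathbf b_i\ne0$. Each additional index then lowers the dimension of such a space, until it is zero.

Now take $D$ as in Proposition 5, large in terms of everything chosen so far. **In Sections 4–6, the constants in $O(\cdot)$ do not depend on $m$, the $\boldsymbol\xi_i$, the $w_i$ or $D$.**

From here on, $\mathbf x_i=(\mathbf a_i,\mathbf b_i)$ denotes a vector of $n$ variables. Form the matrix with

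* rows $(j,s,\beta)$, where $j\in J$ and $m|s|+w\cdot\beta/\theta<D$;
* columns $(q,\gamma)$, where $mK|q|+w\cdot\gamma\le D$.

Here $s,q\in\mathbb Z_{\ge0}^N$ and $\beta,\gamma\in\mathbb Z_{\ge0}^m$. The entry is the coefficient
$$[t^su^\beta]\ (\boldsymbol\alpha^j)^q(1+t)^q\prod_{i=1}^m\big(u_i-j\cdot\mathbf a_i+\mathbf b_i\cdot\log(1+t)\big)^{\gamma_i},\tag{10}$$
where $y^q$ means $\prod_k y_k^{q_k}$. It is homogeneous of degree $\gamma_i-\beta_i$ in $\mathbf x_i$. As $D\to\infty$, the number of rows satisfies
$$M\sim\frac{K^R\theta^mD^d}{d!\,m^Nw_1\cdots w_m}.\tag{11}$$

By Proposition 5, some $M\times M$ minor $\Delta\in F[\mathbf x_1,\dots,\mathbf x_m]$ satisfies
$$\Delta(\boldsymbol\xi_1,\dots,\boldsymbol\xi_m)\ne0.$$
It is homogeneous in $\mathbf x_i$ of degree $\Gamma_i=\sum_{\rm columns}\gamma_i-\sum_{\rm rows}\beta_i\ge0$. We shall use the bounds
$$|s|\le D/m,\quad K|q|\le D/m,\quad|\gamma|\le D/m^2,\quad\log K=O(m),\quad\log M=O(D/m).\tag{12}$$
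For a polynomial $P$ over $\mathbb C_v$, let $\|P\|_v$ be the supremum of $|P|_v$ on the polydisc where all $\|\mathbf x_i\|_v\le1$.

**Lemma 6.** *We have*
$$\sum_iw_i\Gamma_i\le\big(1-\theta+O(1/m)\big)MD,\qquad\sum_vn_v\log\max(1,\|\Delta\|_v)=O(MD/m).$$

*Proof.* Each column has $w\cdot\gamma\le D$. On the standard $d$-dimensional simplex, each coordinate has mean $1/(d+1)$. So the mean of $w\cdot\beta/D$ over the rows tends to $\theta m/(d+1)$ as $D\to\infty$. This gives the first bound.

At an archimedean place, apply Cauchy's inequality to (10) with $|t_k|=1/2$ and $|u_i|=1$. By (12), each entry has norm at most
$$2^{|s|}e^{O(K|q|)}\,O(K)^{|\gamma|}=e^{O(D/m)}.$$
Hence $\|\Delta\|_v\le M!\,e^{O(MD/m)}=e^{O(MD/m)}$.

For the finite places, let $\lambda_i(t)$ be the truncation of $\log(1+t)$ after degree $T_i=\lceil w_i/(\theta m)\rceil$. Consider the substitution
$$u_i\mapsto u_i-\mathbf b_i\cdot\big(\log(1+t)-\lambda_i(t)\big).$$
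It changes $u_i$ by a series of order $>w_i/\theta$. So it acts on power series modulo those of order $\ge D$. It sends $t^su^\beta$ to itself plus terms of lower degree in $u$, so its determinant is $1$. Therefore $\Delta$ is unchanged if we replace $\log(1+t)$ by $\lambda_i(t)$ in the $i$-th factor of (10).

After this replacement, multiply each column by the integer $\prod_i\operatorname{lcm}(1,\dots,T_i)^{\gamma_i}$. By Chebyshev's estimate, its logarithm is $O(\sum_i T_i\gamma_i)=O(D/m)$. Every entry becomes $(\boldsymbol\alpha^j)^q$ times a polynomial with integer coefficients. Also,
$$|(\boldsymbol\alpha^j)^q|_v\le\max(1,\|\boldsymbol\alpha_1\|_v,\dots,\|\boldsymbol\alpha_R\|_v)^{RD/m}.$$
Summing over the finite places gives the second bound. ∎

## 5. The determinant nearly vanishes along every form

For a linear form $L$ and a multi-index $k$, write $L^k=\prod_iL(\mathbf x_i)^{k_i}$. Let $\mathfrak J_L$ be the ideal generated by the $L^k$ with $w\cdot k\ge\rho MD$.

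**Lemma 7.** *Let $m$ be sufficiently large, and let $v\in S$ and $L\in\mathcal L_v$. Then $\Delta=\Delta'+\Delta''$, where both polynomials have coefficients in $\mathbb C_v$ and multidegree $(\Gamma_1,\dots,\Gamma_m)$, and*
$$\Delta'\in\mathfrak J_L,\qquad\|\Delta''\|_v\le e^{-mMD}.$$

*Proof.* We first express each row of the minor in the form
$$\operatorname{row}(j,s,\beta)=\sum_{\substack{\mu\ge\beta\\ w\cdot\mu\le D}}\ \sum_\tau C_{j,s,\beta}(\tau,\mu)\,L^{\mu-\beta}\,\Phi_{\tau,\mu}.\tag{13}$$
Here the $C$'s are scalars, and $\Phi_{\tau,\mu}$ is a row vector depending only on the label $(\tau,\mu)$. Its entry in column $(q,\gamma)$ has multidegree $\gamma-\mu$. For this purpose put
$$f_{j,\mu}^{q,\gamma}(z)=[U^\mu]\ (\boldsymbol\alpha^j)^q\exp(q\cdot z)\prod_i(U_i-j\cdot\mathbf a_i+\mathbf b_i\cdot z)^{\gamma_i}.$$

**Algebraic forms.** Let $L=e\cdot\mathbf b$, where we may suppose $e_1\ne0$. Write $\log(1+t)=\zeta e+z'$ with $z'_1=0$. Then $\zeta$ and $z'$ are power series in $t$ without constant term. The series in (10) equals
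$$\exp\big((q\cdot e)\zeta\big)\sum_\mu f^{q,\gamma}_{j,\mu}(z')\prod_i\big(u_i+\zeta L(\mathbf x_i)\big)^{\mu_i}.$$

Take labels $\tau=(j,l,s')$, with $l\in\mathbb Z$ and $s'\in\mathbb Z_{\ge0}^{N-1}$. If $q\cdot e=l$, let the entry of $\Phi_{\tau,\mu}$ be the coefficient of $z'^{\,s'}$ in $f^{q,\gamma}_{j,\mu}(z')$. Otherwise let it be $0$. Then (13) holds, with the same $j$ in the row and in the label, and with
$$C=\binom\mu\beta[t^s]\,\zeta^{|\mu-\beta|}\exp(l\zeta)\,z'^{\,s'}.$$
Only labels with $|s'|\le D$ and $|l|=O(D/K)$ are needed. So there are $O(K^{R-1}D^N)$ values of $\tau$.

**Logarithmic forms.** Let $L=j_*\cdot\mathbf a+\ell\cdot\mathbf b$, with $j_*\neq0$. Write each $j\in J$ as $j_0+kj_*$, where $0\le k<K$, $j_0\in J$ and $j_0-j_*\notin J$. There are $O(K^{R-1})$ such $j_0$.

Put $z=k\ell+\log(1+t)$. Since $\exp\ell=\boldsymbol\alpha^{j_*}$, we have $\boldsymbol\alpha^j(1+t)=\boldsymbol\alpha^{j_0}\exp z$. Moreover,
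$$u_i-j\cdot\mathbf a_i+\mathbf b_i\cdot\log(1+t)=\big(u_i-kL(\mathbf x_i)\big)-j_0\cdot\mathbf a_i+\mathbf b_i\cdot z.$$
So the series in (10) equals
$$\sum_\mu f^{q,\gamma}_{j_0,\mu}(z)\prod_i\big(u_i-kL(\mathbf x_i)\big)^{\mu_i}.$$

If $v$ is archimedean, put $\Omega=2(K\|\ell\|_v+1)$ and let $\|t\|_v\le1/2$. If $v\mid p$, put $\Omega=p^2$ and let $\|t\|_v\le p^{-3}$. In both cases $\|z/\Omega\|_v\le1/2$. Also, $f^{q,\gamma}_{j_0,\mu}$ converges on the polydisc of radius $|\Omega|_v$. By (12), it is bounded there by $e^{O(D/m)}$ when all $\|\mathbf x_i\|_v\le1$.

Take labels $\tau=(j_0,\nu)$ with $\nu\in\mathbb Z_{\ge0}^N$. Let the entry of $\Phi_{\tau,\mu}$ be $\Omega^{|\nu|}[z^\nu]f^{q,\gamma}_{j_0,\mu}$. Then (13) holds, with $j_0$ determined by the row, and with
$$C=\binom\mu\beta(-k)^{|\mu-\beta|}\,[t^s]\,(z/\Omega)^\nu.$$
Since $|\mu|\le D/m^2$, Cauchy's inequality and (12) give
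$$\|\text{each entry of }\Phi_{\tau,\mu}\|_v\le e^{O(D/m)},\qquad|C|_v\le2^{-|\nu|}e^{O(D/m)}.\tag{14}$$

**Counting labels.** Call a label $(\tau,\mu)$ *low* if $w\cdot\mu\le AD$ and, in the logarithmic case, also $|\nu|\le m^2D$. In both cases the number of low labels is
$$O\Big(K^{R-1}(m^2D)^N\,\frac{(AD)^m}{m!\,w_1\cdots w_m}\Big).$$
By (11), its ratio to $M$ is
$$O\big(m^{4N}(A/\theta)^m/K\big).$$
This tends to $0$ as $m\to\infty$, because $A/\theta<Q$. So for large $m$ there are at most $\delta M/2$ low labels.

**Expanding the determinant.** Insert (13) into $\Delta$ and expand by multilinearity. Each term assigns a label to every row, and it vanishes unless the $M$ labels are distinct. All terms lie in the finite-dimensional space of polynomials of multidegree $(\Gamma_i)$. The expansion is finite in the algebraic case, and it converges absolutely by (14) in the logarithmic case.

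Let $\Delta'$ be the sum of the terms in which at least $(1-\delta)M$ rows have $w\cdot\mu>AD$. Every row has $\mu\ge\beta$ and $w\cdot\beta<\theta D$. So in each such term
$$\sum_{\rm rows}w\cdot(\mu-\beta)\ge(1-\delta)(A-\theta)MD=\rho MD.$$
Thus $\Delta'\in\mathfrak J_L$.

In any other nonzero term, more than $\delta M$ rows have $w\cdot\mu\le AD$, and at most $\delta M/2$ of these have low labels. In the algebraic case this is impossible, so $\Delta''=0$.

In the logarithmic case, at least $\delta M/2$ rows have $|\nu|>m^2D$. Use one half of the exponent in each factor $2^{-|\nu|}$ to record this saving, and the other half to sum the series. There are at most $(D+1)^m=e^{O(D/m)}$ values of $\mu$. Hence
$$\|\Delta''\|_v\le M!\,e^{O(MD/m)}\,2^{-\delta m^2MD/4}\Big(\sum_\nu2^{-|\nu|/2}\Big)^M\le e^{-mMD}$$
for large $m$. ∎

## 6. Proof of Theorem 1

Let $v\in S$, and put $c_v=\sum_{L\in\mathcal L_v}c_{v,L}$. The forms in $\mathcal L_v$ are linearly independent over $\mathbb C_v$. Complete them to a basis by adding coordinate forms. Use this basis as new coordinates in each $\mathbf x_i$. Every $\mathfrak J_L$ with $L\in\mathcal L_v$ is then a monomial ideal.

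We have $\sum_i\Gamma_i\le MD/m^2$. So there are at most $e^{O(MD/m)}$ monomials of multidegree $(\Gamma_i)$. The unit polydisc contains a polydisc of fixed radius in the new coordinates. By Cauchy's inequality, the coefficients of any polynomial $P$ of this multidegree are therefore at most $e^{O(MD/m)}\|P\|_v$ in absolute value.

Rescale each $\boldsymbol\xi_i$ to have $v$-adic norm $1$, and evaluate $\Delta$ at the rescaled points. By (3), every monomial has absolute value at most $1$. There are two kinds of monomial.

* A monomial lying in all the $\mathfrak J_L$ has absolute value at most $e^{-c_v\rho MD}$, by (3).
* A monomial outside some $\mathfrak J_L$ has the same coefficient in $\Delta$ as in the corresponding $\Delta''$. By Lemma 7, that coefficient is at most $e^{-mMD+O(MD/m)}$.

For $m\ge c_v\rho$ we conclude that
$$\log|\Delta(\boldsymbol\xi_1,\dots,\boldsymbol\xi_m)|_v\le\sum_i\Gamma_i\log\|\boldsymbol\xi_i\|_v+\log\max(1,\|\Delta\|_v)-c_v\rho MD+O(MD/m).$$
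For $v\notin S$, homogeneity gives the same inequality without the last two terms.

Multiply by $n_v$ and sum over all places. Since $\Delta(\boldsymbol\xi_1,\dots,\boldsymbol\xi_m)\in F^\times$, the left side sums to zero by the product formula. Using $\log H(\boldsymbol\xi_i)\le w_i$ and Lemma 6, we obtain
$$0\le\big(1-\theta-\kappa\rho+O(1/m)\big)MD.$$
For large $m$ this contradicts (4). ∎

## 7. Proofs of the corollaries

**Corollary 2.** Take $F=\mathbb Q$, $R=1$ and $\boldsymbol\alpha_1=(\alpha_1,\dots,\alpha_N)$, with $\mathbf x=(b_0,b_1,\dots,b_N)$. At $\infty$ use the forms $\Lambda_\infty,b_1,\dots,b_N$. At $p\in S_0$ use the logarithmic form $j\Lambda_p$, where $j\ge1$ is chosen so that all $\alpha_k^j\equiv1\pmod{p^2}$.

For primitive integer vectors outside finitely many hyperplanes $e\cdot\mathbf b=0$, Theorem 1 gives (1). Multiplying $\mathbf x$ by a positive integer does not decrease the left side of (1) or increase the right side. So (1) holds for all integer vectors outside these hyperplanes.

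We treat the hyperplanes by induction on $N$. For $N=1$ they contain no vector with $\mathbf b\neq0$. For $N>1$, suppose that $e\cdot\mathbf b=0$ with, say, $e_N\ne0$. Then at each place under consideration,
$$e_N\Lambda=e_Nb_0+\sum_{k<N}b_k\log\big(\alpha_k^{e_N}\alpha_N^{-e_k}\big).$$
The $N-1$ new rationals satisfy the hypotheses, and $(b_1,\dots,b_{N-1})\ne0$. The induction hypothesis gives (1).

Taking $S_0=\{p\}$ and using $|\Lambda_\infty|\ll B$ gives the $p$-adic bound.

For (2), apply Theorem 1 with a single $\mathbf b$-variable $q$ and the $N$ points $\alpha_k\in\mathbb Q^\times$. Use the forms $q$ and $a_k+q\log\alpha_k$ at $\infty$. By multiplicative independence, the only special hyperplane is $q=0$. Let $-a_k$ be the integer nearest to $q\log\alpha_k$. Then $H(\mathbf x)\le\|\mathbf x\|_\infty\asymp q$, and (2) follows. ∎

**Corollary 3.** Let $S_0$ be the set of primes dividing $c$. For $u\in\mathbb Z_p^\times$ we have $|\log_pu|_p\le|u\pm1|_p$ for either sign. Hence
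$$\prod_{p\in S_0}|x\log_pa-y\log_pb|_p\le\prod_{p\in S_0}|a^x\pm b^y|_p\le c^{-z}.$$
Apply (1) with $(b_0,b_1,b_2)=(0,x,-y)$, and use $|\Lambda_\infty|\ll\max(x,y)$. ∎

**Corollary 4(a).** Put $\lambda=\log\alpha$ and $B=\max_k|b_k|$. Take $R=1$ and $\boldsymbol\alpha_1=(\alpha^{c_1},\dots,\alpha^{c_N})$. Let $S$ consist of the unique archimedean place of $F$ and the places above $S_0$. Use the forms $b_1,\dots,b_N$ at every place of $S$. At the archimedean place use also the logarithmic form
$$L=a+\lambda\sum_kc_kb_k.$$

Let $h$ be the integer nearest to $q\xi$, and put $\mathbf x=(-h/\beta,b_1,\dots,b_N)$. Then $|L(\mathbf x)|=\langle q\xi\rangle/|\beta|$ and $H(\mathbf x)\ll B$. The $b_k$ are $S$-units, and $\|\mathbf x\|_v\le\max(1,|\beta|_v^{-1})$ at finite places. Therefore
$$H(\mathbf x)^{N+1}\Pi(\mathbf x)=|L(\mathbf x)|\prod_{\substack{v\in S\\ v\text{ finite}}}\|\mathbf x\|_v^{n_v}\prod_{v\notin S}\|\mathbf x\|_v^{(N+1)n_v}\ll\langle q\xi\rangle.$$
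Theorem 1 now gives the assertion outside finitely many special hyperplanes.

On the hyperplane $a=0$ we have $\langle q\xi\rangle=|q\xi|\ge|\xi|$. Suppose instead that $e\cdot\mathbf b=0$ with, say, $e_N\ne0$. Then $N\ge2$ and
$$e_Nq=\sum_{k<N}(e_Nc_k-e_kc_N)b_k.$$
Since $\langle e_Nq\xi\rangle\le|e_N|\langle q\xi\rangle$, induction on $N$ completes the proof. ∎

**Corollary 4(b).** Consider the $P(l)+1$ blocks of length $l$ that begin just after positions $0,1,\dots,P(l)$ in the expansion of the fractional part of $\xi$. Two of them coincide. So there are $0\le r<s\le P(l)$ with $\langle(g^s-g^r)\xi\rangle\le g^{-l}$. By part (a),
$$g^{-l}\gg g^{-\varepsilon s}\ge g^{-\varepsilon P(l)}.$$
Thus $P(l)\ge l/\varepsilon-O_\varepsilon(1)$ for every $\varepsilon>0$, and so $P(l)/l\to\infty$. A sequence generated by a finite automaton satisfies $P(l)=O(l)$ by Cobham's theorem [Co]. ∎

## References

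[AB] B. Adamczewski and Y. Bugeaud, *On the complexity of algebraic numbers I. Expansions in integer bases*, Ann. of Math. 165 (2007), 547–565.

[BK] Y. Bugeaud and D. H. Kim, *On the $b$-ary expansions of $\log(1+1/a)$ and $e$*, Ann. Sc. Norm. Super. Pisa Cl. Sci. 17 (2017), 931–947.

[C1] G. V. Chudnovsky, *Irrationality exponents of logarithmic numbers: values, quotients, and graded approximation*, arXiv:2610.28079.

[C2] G. V. Chudnovsky, *Linear forms in logarithms of rational numbers: an ineffective measure with the best possible exponent*, arXiv:2611.30820.

[C3] G. V. Chudnovsky, *Logarithms of algebraic numbers: the irrationality exponent and the rank of conjugate ratios*, arXiv:2611.35134.

[CC] G. V. Chudnovsky and D. V. Chudnovsky, *Linear forms in logarithms of algebraic numbers and the rank of conjugate tuples*, arXiv:2611.39117.

[Co] A. Cobham, *Uniform tag sequences*, Math. Systems Theory 6 (1972), 164–192.

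[FM] S. Ferenczi and C. Mauduit, *Transcendence of numbers with a low complexity expansion*, J. Number Theory 67 (1997), 146–161.

[HL] Y. Hu and M. Le, *An upper bound for the number of solutions of ternary purely exponential Diophantine equations*, arXiv preprint, February 2017.

[La] S. Lang, *Elliptic Curves: Diophantine Analysis*, Springer, 1978, introduction to Chapters X and XI.

[LJZ] J. Liu, K. Jiang and P. Zhang, *Irrationality exponents of logarithms of positive rational numbers*, arXiv:2610.10192.

[Lz] R. Lazarsfeld, *Positivity in Algebraic Geometry I*, Springer, 2004.

[Ma] E. M. Matveev, *An explicit lower bound for a homogeneous rational linear form in logarithms of algebraic numbers II*, Izv. Math. 64 (2000), 1217–1269.

[MP] T. Miyazaki and I. Pink, *Number of solutions to a special type of unit equations in two variables*, arXiv:2006.15952.

[OA] OpenAI, *The irrationality exponent of $\pi$ is 2*, preprint, 24 September 2026, github.com/openai/math.

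[S1] W. M. Schmidt, *Norm form equations*, Ann. of Math. 96 (1972), 526–551.

[S2] H. P. Schlickewei, *The $\mathfrak p$-adic Thue–Siegel–Roth–Schmidt theorem*, Arch. Math. 29 (1977), 267–270.

[Y] Y.-K. Yu, *Ridout's theorem for $\pi$*, arXiv:2612.11441.

[Yu] K. Yu, *$p$-adic logarithmic forms and group varieties III*, Forum Math. 19 (2007), 187–280.

[Z] *The base-$b$ irrationality exponent of $\pi$ is one*, arXiv:2612.06532.
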